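\documentclass[a4paper,11pt]{amsart}
\usepackage[a4paper,margin=25mm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{enumerate}
\usepackage[ruled]{algorithm}
\usepackage[noend]{algpseudocode}
\usepackage{hyperref}

\newcommand{\Ocomp}{\mathcal O}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\NPclass}{\textnormal{\textsf{NP}}}
\newcommand{\SVP}{\textnormal{\textsf{GapSVP}}}
\newcommand{\wordtest}{\textnormal{\textsf{WordTest}}}
\newcommand{\numbertest}{\textnormal{\textsf{NumberTest}}}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{fact}{Fact}

\begin{document}

\title[Smallest grammars, addition chains and lattices]
{Approximating smallest grammars and shortest addition chains is as hard as worst-case lattice problems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
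The smallest grammar for a word of length $N$ can be approximated within a factor $\Ocomp(\log N)$.
For a word $a^n$ the problem asks for a shortest addition chain for $n$,
and Brauer's method from 1939 solves it with additive error $(1+o(1))\log n/\log\log n$.
We show that both guarantees are essentially optimal,
assuming only the \emph{worst-case} hardness of approximating the length of a shortest vector in a general lattice.

For addition chains the bound is tight, including the leading constant.
A polynomial-time algorithm with additive error $(1-\varepsilon)\log n/\log\log n$, for a single number $n$ given in binary,
yields a randomised polynomial-time algorithm for the lattice problem with a polynomial approximation factor.
For grammars, a ratio $(\log N)^{1-\varepsilon}$ on binary words yields a quasi-polynomial factor in quasi-polynomial time.
A ratio $o(\log N/(\log\log N)^5)$ already yields a factor $2^{d^\delta}$ in time $2^{d^\delta}$ for every $\delta>0$, where $d$ is the dimension.
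The proofs show that certain pseudorandom matrices, obtained from the learning with errors problem, can be built with very few additions.
\end{abstract}

\maketitle

\section{Introduction}

\subsection*{Grammar based compression}
A context-free grammar that generates a single word is a compressed representation of that word,
and many algorithms run on it in time that depends mostly on the size of the grammar.
One would therefore like to compute a grammar whose size is close to the minimum, denoted by $g$.
Finding the minimum is \NPclass-hard~\cite{StorerSzymanski,Charikar},
also over a fixed alphabet~\cite{Casel} and even over a binary one~\cite{Chen}.
The main question is thus how well it can be approximated.

Over a one-letter alphabet only lengths matter and a grammar becomes an \emph{addition chain}:
a sequence that starts with $1$ and in which every other element is a sum of two earlier ones.
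Short addition chains describe the fastest ways of computing $x^n$ by multiplications,
and they have been studied since the nineteenth century~\cite[\S4.6.3]{Knuth}.

\subsection*{Previous approximation algorithms}
Rytter~\cite{Rytter} and Charikar et~al.~\cite{Charikar} obtained the ratio $\Ocomp(\log(N/g))$ for words of length $N$.
The same ratio was later reached in other ways, for instance by Sakamoto~\cite{Sakamoto},
and Je\.z~\cite{Jez} showed that it suffices to pair letters repeatedly, guided by the LZ77 factorisation.
These analyses compare the output with the size of the factorisation.
Bille et~al.~\cite{Bille} recently proved that $g$ can exceed this size by a factor $\Omega(\log N)$, so the comparison cannot give more.
This limits one method of analysis, but it says nothing about algorithms in general.

For a single number $n$, Brauer~\cite{Brauer} constructed a chain of length $\log n+(1+o(1))\log n/\log\log n$.
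As every chain has length at least $\log n$, the second term bounds the additive error.
Erd\H{o}s~\cite{Erdos} proved that almost all numbers need this many steps.
His result leaves open whether an efficient algorithm can do better on the numbers that do have shorter chains.
Yao~\cite{Yao} gave a method for sets of numbers; its ratio is $\Ocomp(\log n/\log\log n)$, where $n$ is the largest element.

\subsection*{Previous lower bounds}
The published lower bounds are far from these guarantees.
Charikar et~al.~\cite{Charikar} proved that a ratio below $8569/8568$ is \NPclass-hard to achieve.
They also observed that a ratio $o(\log N/\log\log N)$ for grammars would improve on Yao's method,
which is evidence of difficulty but not a lower bound.
Downey, Leong and Sethi~\cite{DLS} proved that finding a shortest chain for a \emph{set} of numbers is \NPclass-hard;
see~\cite{Fiege} for variants with shifts and subtractions.
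We know of no published super-constant lower bound for grammars,
and of no published hardness result for the addition chain of one number.

\subsection*{Contribution of this paper}
We relate both problems to $\SVP_\gamma$, the problem of approximating the length of a shortest nonzero vector
in an arbitrary $d$-dimensional lattice within a factor $\gamma$.
For every fixed $\varepsilon>0$, a polynomial-time algorithm with the guarantee on the left
gives a classical randomised algorithm for \SVP{} with the guarantee on the right.
\begin{center}
\renewcommand{\arraystretch}{1.25}
\begin{tabular}{lll}
\hline
problem & guarantee & factor and time for \SVP\\
\hline
addition chain for $n$ & error $(1-\varepsilon)\log n/\log\log n$ & polynomial\\
smallest grammar & ratio $(\log N)^{1-\varepsilon}$ & quasi-polynomial\\
smallest grammar & ratio $o(\log N/(\log\log N)^5)$ & $2^{d^\delta}$, for every $\delta>0$\\
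\hline
\end{tabular}
\end{center}
The first row is Theorem~\ref{thm: number}, the other two are Theorem~\ref{thm: word}.
So, unless lattice problems are much easier than believed,
Brauer's method is an optimal approximation algorithm up to a factor $1+o(1)$ in its error,
and the simple algorithm of~\cite{Jez} is optimal up to a power of $\log\log N$.
The bounds apply already to estimating the optimum.
For grammars they hold over a binary alphabet and against quasi-polynomial time.

The proofs combine several known ideas.
That pseudorandom objects of low complexity make complexity hard to estimate
is the principle behind natural proofs~\cite{RazborovRudich} and the hardness of circuit minimisation~\cite{Allender}.
The encoding of numbers as runs of a letter comes from~\cite{Charikar}.
Pseudorandom matrices that are close to low rank are standard in lattice cryptography~\cite{GKPV},
as is the binary decomposition of samples~\cite{MP,BLMR}.
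Pseudorandom matrices with fast evaluation circuits were studied, for other purposes, in~\cite{BravermanNewman,VZ}.
We also use an identity of Sch\"onhage~\cite{Schonhage}, in the spirit of Coppersmith's rectangular matrix multiplication~\cite{Coppersmith}.
What has to be shown here is that a model as weak as addition chains can produce pseudorandom numbers at a very small cost.
Such a chain cannot subtract, multiply or reduce modulo anything,
and the whole gap available to us is only logarithmic.

\subsubsection*{Note on the assumption}
Our results are not \NPclass-hardness results:
for the factors that appear here \SVP{} lies in $\NPclass\cap\textsf{coNP}$~\cite{AharonovRegev}.
Its worst-case hardness is, however, the basic assumption of lattice cryptography.
The known algorithms achieve a factor $\beta^{\Ocomp(d/\beta)}$ in time $2^{\Ocomp(\beta)}$, see~\cite{Schnorr,GamaNguyen}.
In quasi-polynomial time this is a factor $2^{d^{1-o(1)}}$,
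and the last row of the table is out of their reach for every $\delta<1/2$.

\section{Notions}
Logarithms are binary. A function of $N$ is \emph{quasi-polynomial} if it is at most $2^{(\log N)^{\Ocomp(1)}}$.

\subsection*{SLP}
A \emph{straight-line programme} (SLP) is a sequence of nonterminals $X_1,\ldots,X_g$, each with one rule.
The rule is $X_i\to a$ for a letter $a$, or $X_i\to X_jX_k$ with $j,k<i$.
The SLP generates the word derived from $X_g$ and its \emph{size} is $g$.
We write $g(w)$ for the least size of an SLP generating $w$.
Allowing arbitrary rules and counting their total length changes the optimum only by a constant factor,
so Theorem~\ref{thm: word} covers that measure too.

\subsection*{Addition chains}
An \emph{addition chain} of \emph{length} $r$ is a sequence $1=x_0,x_1,\ldots,x_r$
in which every $x_i$ with $i>0$ equals $x_j+x_k$ for some $j,k<i$.
We do not require it to be increasing.
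By $\ell(n)$ we denote the least length of a chain containing $n$; thus $g(a^n)=\ell(n)+1$.
The \emph{binary method} (double and add) reaches any positive number $n\le 2^L$ in at most $2L$ steps.

\begin{fact}[Erd\H{o}s~\cite{Erdos}, see also {\cite[\S4.6.3, Theorem~E]{Knuth}}]
\label{fact: erdos}
Fix $\eta>0$ and choose an integer $n$ uniformly from $[2^m,2^{m+1})$.
Then $\ell(n)>m+(1-\eta)m/\log m$ with probability tending to $1$ as $m\to\infty$.
\end{fact}

\subsection*{Approximation}
An approximation algorithm may be randomised, and it needs to return only a number $v$.
It has \emph{ratio} $\rho$ if $\mathrm{opt}\le v\le\rho\cdot\mathrm{opt}$ with probability at least $2/3$.
It has \emph{additive error} $\Delta$ if $\mathrm{opt}\le v\le\mathrm{opt}+\Delta$ with probability at least $2/3$.

\subsection*{Lattices}
An instance of $\SVP_\gamma$ consists of a basis of a $d$-dimensional lattice and a number $r$.
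The task is to distinguish the case in which some nonzero lattice vector has Euclidean length at most $r$
from the case in which all of them are longer than $\gamma r$.
In running times we omit polynomial factors in the bit length of the instance, and we assume that $d$ is large enough.

Let $q=2^d$ and $\alpha>0$.
A \emph{learning with errors} (LWE) \emph{sample} with a secret $\mathbf s\in\ZZ_q^d$ is a pair
\[
	\bigl(\mathbf a,\ \langle\mathbf a,\mathbf s\rangle/q+e \bmod 1\bigr)\in\ZZ_q^d\times[0,1),
\]
where $\mathbf a$ is uniform and $e$ is an independent Gaussian with density proportional to $\exp(-\pi e^2/\alpha^2)$.
As usual, we ignore the negligible effect of storing reals with polynomially many bits.
All that we need about lattices is the following statement.
It combines Peikert's classical version~\cite{Peikert} of Regev's reduction~\cite{Regev}
with the search-to-decision reduction of Micciancio and Peikert~\cite[Theorem~3.1]{MP}; see also~\cite[Section~2]{BLPRS}.

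\begin{fact}
\label{fact: lwe}
Let $2^{-d/2}\le\alpha\le1/d$.
Suppose that a procedure distinguishes, with advantage $d^{-\Ocomp(1)}$,
polynomially many LWE samples with a common uniform secret from equally many uniform elements of $\ZZ_q^d\times[0,1)$.
Then a classical randomised polynomial-time algorithm with access to this procedure solves $\SVP_{d^2/\alpha}$ on every instance of dimension $d$.
\end{fact}

(The factor in the cited results is $d\,(\log d)^{\Ocomp(1)}/\alpha$; we rounded it up.)

\subsection*{Simple matrices}
An \emph{$L$-bit matrix} has integer entries in $[0,2^L)$.
We call an $L$-bit $K\times K$ matrix $Y$ \emph{$R$-simple} if
\begin{equation}
\label{eq: simple}
	Y\equiv UZ+E\pmod{2^L},
\end{equation}
where $U$ is an $L$-bit $K\times R$ matrix, $Z\in\{0,1\}^{R\times K}$,
and $E$ is an integer matrix with entries in $[-2R,2R]$.
Padding with zeroes shows that an $R$-simple matrix is $R'$-simple for every $R'\ge R$.

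\section{Intuition}

\subsection*{Random and pseudorandom numbers}
A rule of a grammar of size $G$ is described by about $2\log G$ bits.
Hence a word that encodes $k$ random $L$-bit numbers needs $\Omega(L/\log(kL))$ rules per number.
Its length is exponential in $L$, so for moderate $k$ this is almost $\log N$ rules per number.
If some numbers look random but cost only a few additions each,
then a good approximation algorithm tells them from truly random ones.
The entries of simple matrices are such numbers:
an algorithm that tells all simple matrices from random ones also recognises LWE samples.

\subsection*{Building many numbers}
When $K$ is much larger than $R$, the matrix $U$ has far fewer entries than $Y$ and we can build them by the binary method.
Each entry of $UZ$ is then a sum of at most $R$ known numbers.
This is too expensive, because $R$ grows with the dimension of the lattice and is larger than $L$.
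Fast matrix multiplication removes the difficulty.
Once $Z$ is fixed, a bilinear algorithm only adds, subtracts and multiplies by known small integers.
We are free to use many independent matrices, so a power of Sch\"onhage's identity can be applied directly.
It costs $\Ocomp(\log^4R)$ operations per entry.

Subtraction is avoided by keeping, for each value, positive representatives of it and of its negation modulo $2^L$.
The result then differs from the desired entry in a few low bits, because of $E$,
and in a few high bits, because we never reduce modulo $2^L$.
We cannot remove the high bits, but we can fill them up to a fixed value.

\subsection*{Building one number}
For the second result we use the entries of $Y$ as the digits of one number in base $2^L$.
A column of $U$ then becomes one long number, and adding it handles $K$ digits in a single step,
so no fast multiplication is needed.
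The overflow of a digit spills into the low bits of the next one, where it is corrected together with $E$.
Apart from the doublings, which every chain needs, we pay about one step per digit.
A random number needs $L/\log\log n$ steps per digit.
Taking $L$ to be a large multiple of $\log\log n$ makes the first cost a small fraction of the second.

\section{The reductions}
Both reductions turn an approximation algorithm $\mathcal A$ into a \emph{test}
that should accept simple matrices and reject random ones.
In both of them $d$ is the dimension of the lattice, and the number of bits $L$ is chosen later.

\subsection*{Encoding by a word}
Let $s=\lceil\log d\rceil$ and
\begin{equation}
\label{eq: parameters}
	R=4^s,\qquad K=3^{9s},\qquad T=\binom{10s}{s},\qquad k=TK^2 .
\end{equation}
Note that $R\ge d^2$.
The terms $\binom{10s}{j}9^{10s-j}$, for $j=0,\ldots,10s$, sum to $10^{10s}$.
The largest one is obtained for $j=s$ and equals $k$. Therefore
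\begin{equation}
\label{eq: k}
	\frac{10^{10s}}{10s+1}\le k\le10^{10s},
\end{equation}
and all parameters in~\eqref{eq: parameters} are polynomial in $d$.

\begin{algorithm}[H]
	\caption{\wordtest, for $L$-bit $K\times K$ matrices $Y_1,\ldots,Y_T$}
	\begin{algorithmic}[1]
		\State list the entries of $Y_1,\ldots,Y_T$ in a fixed order as $y_1,\ldots,y_k$
		\State $w\gets a^{4^L+y_1}\,b\;a^{4^L+y_2}\,b\cdots a^{4^L+y_k}\,b$
		\State $v\gets\mathcal A(w)$ \Comment{Estimate of $g(w)$}
		\State accept if and only if $v\le kL/(140s)$
	\end{algorithmic}
\end{algorithm}

\subsection*{Encoding by a number}
The second test takes a single matrix, with $K=d^3$, and it depends on a constant $\varepsilon\in(0,1)$.
Its leading digit is random, so that a uniform matrix gives a uniform number in $[2^m,2^{m+1})$.

\begin{algorithm}[H]
	\caption{\numbertest, for an $L$-bit matrix $Y=(Y_{ij})_{0\le i,j<K}$}
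	\begin{algorithmic}[1]
		\State choose an integer $t\in[2^L,2^{L+1})$ uniformly at random
		\State $n\gets t\cdot2^{LK^2}+\sum_{i,j}Y_{ij}\,2^{L(jK+i)}$
		\State $m\gets L(K^2+1)$ \Comment{$m=\lfloor\log n\rfloor$}
		\State $v\gets\mathcal A(n)$ \Comment{Estimate of $\ell(n)$}
		\State accept if and only if $v\le m+(1-\varepsilon/2)\,m/\log m$
	\end{algorithmic}
\end{algorithm}

\section{Analysis}
We first show that any successful test solves the lattice problem.

\begin{lemma}
\label{lem: test}
Let $K$, $T$, $L$ be polynomially bounded and efficiently computable functions of $d$, with $\log d\le L\le d/2$.
Suppose that a randomised test on $T$-tuples of $L$-bit $K\times K$ matrices
\begin{itemize}
	\item accepts every tuple of $d^2$-simple matrices with probability at least $2/3$, and
	\item accepts a uniformly random tuple with probability at most $1/2$.
\end{itemize}
Then $\SVP_{d^22^L}$ can be solved in randomised polynomial time with access to this test.
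\end{lemma}

\begin{proof}
Put $\alpha=2^{-L}$ and stack the $T$ matrices into one matrix with $TK$ rows.
Choose independent uniform vectors $\mathbf a_1,\ldots,\mathbf a_K,\mathbf s_1,\ldots,\mathbf s_{TK}\in\ZZ_q^d$
and independent Gaussian errors $e_{ij}$, and let
\begin{equation}
\label{eq: pseudo}
	Y_{ij}=\Bigl\lfloor2^L\bigl(\langle\mathbf a_j,\mathbf s_i\rangle/q+e_{ij}\bmod1\bigr)\Bigr\rfloor .
\end{equation}
With probability at least $1-2TK^2\exp(-\pi d^2)=1-o(1)$ all errors satisfy $|e_{ij}|\le d\alpha$.
We claim that all $T$ matrices are then $d^2$-simple.

Index the inner dimension by the $d^2$ pairs $(h,p)$ with $1\le h\le d$ and $0\le p<d$.
Let $Z_{(h,p),j}$ be the bit of weight $2^p$ in the coordinate $\mathbf a_j[h]$, and let
\[
	\theta_{i,(h,p)}=2^L\bigl(2^p\,\mathbf s_i[h]/q\bmod1\bigr),\qquad U_{i,(h,p)}=\lfloor\theta_{i,(h,p)}\rfloor .
\]
Modulo $2^L$, the real number under the floor in~\eqref{eq: pseudo} equals $(\theta Z)_{ij}+2^Le_{ij}$.
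Replacing $\theta$ by $U$ changes it by at most $d^2$, the error term is at most $d$ in absolute value,
and the floor changes it by less than $1$.
So~\eqref{eq: simple} holds with $|E_{ij}|\le d^2+d+1\le2d^2$, as claimed.
In particular, the test accepts~\eqref{eq: pseudo} with probability at least $2/3-o(1)$.

Now we are given $K$ pairs $(\mathbf a_j,b_j)$, which are either LWE samples or uniform.
Choose a row $i^*$ uniformly at random and fill it with the numbers $\lfloor2^Lb_j\rfloor$.
Fill the earlier rows according to~\eqref{eq: pseudo}, using the given $\mathbf a_j$ with fresh secrets and errors.
Fill the later rows uniformly at random, and run the test.
Let $\pi_i$ be its acceptance probability when the first $i$ rows follow~\eqref{eq: pseudo} and the others are uniform.
For a fixed $i^*$ we accept LWE samples with probability $\pi_{i^*}$ and uniform pairs with probability $\pi_{i^*-1}$.
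The advantage is thus $(\pi_{TK}-\pi_0)/(TK)\ge(1/6-o(1))/(TK)$, and Fact~\ref{fact: lwe} applies.
\end{proof}

Next we compute the products $UZ$ cheaply.
By a \emph{circuit} we mean an acyclic circuit with integer inputs, one of which is the constant $0$,
whose gates compute $\pm x\pm y$ from two earlier values $x,y$.

\begin{lemma}
\label{lem: circuit}
Let $R,K,T,k$ be as in~\eqref{eq: parameters} and fix $Z_1,\ldots,Z_T\in\{0,1\}^{R\times K}$.
There is a circuit with $\Ocomp(ks^4)$ gates and depth $\Ocomp(s)$ that, given integer $K\times R$ matrices $U_1,\ldots,U_T$,
computes all entries of $U_1Z_1,\ldots,U_TZ_T$.
The constants do not depend on $Z_1,\ldots,Z_T$.
\end{lemma}

\begin{proof}
The proof has three parts.

\subsubsection*{The identity}
This part is due to Sch\"onhage~\cite{Schonhage}.
Let $I=\{1,2,3\}\cup\{1,2\}^2$.
Consider two vectors indexed by $I$:
the vector $\mathbf x$ with entries $x_i$ and $u_{ij}$, and the vector $\mathbf z$ with entries $z_j$ and $v_{ij}$.
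Extend $u$ and $v$ to $3\times3$ matrices by
\begin{align*}
	u_{i3}&=0\quad(i\le3), & u_{3j}&=-u_{1j}-u_{2j}\quad(j\le2),\\
	v_{3j}&=0\quad(j\le3), & v_{i3}&=-v_{i1}-v_{i2}\quad(i\le2).
\end{align*}
For a formal variable $\lambda$ form the ten products
\[
	p_{ij}=(x_i+\lambda u_{ij})(z_j+\lambda v_{ij})\quad(1\le i,j\le3),\qquad p_0=(x_1+x_2+x_3)(z_1+z_2+z_3).
\]
The columns of $u$ and the rows of $v$ sum to zero, and $u_{ij}v_{ij}=0$ if $i=3$ or $j=3$. Hence
\begin{equation}
\label{eq: identity}
	\lambda^2p_{ij}\equiv\lambda^2x_iz_j\pmod{\lambda^3},\qquad
	\sum_{i,j\le3}p_{ij}-p_0=\lambda^2\sum_{i,j\le2}u_{ij}v_{ij}.
\end{equation}
Index the ten left-hand sides by $O=\{1,2,3\}^2\cup\{*\}$, where $*$ stands for the last one.
Together they form the vector $C(A\mathbf x\circ B\mathbf z)$,
where $\circ$ is the entrywise product and $A,B,C$ are matrices over $\ZZ[\lambda]$ of sizes $10\times7$, $10\times7$ and $10\times10$.
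Every nonzero entry of these matrices is a power of $\lambda$ up to sign, and a row of $A$ or $B$ has at most three nonzero entries.
Comparing coefficients in~\eqref{eq: identity} gives
\begin{equation}
\label{eq: tensor}
	\sum_pC_{op}A_{p\mu}B_{p\nu}\equiv\lambda^2\tau_{o\mu\nu}\pmod{\lambda^3}\qquad(o\in O,\ \mu,\nu\in I).
\end{equation}
Here $\tau_{o\mu\nu}=1$ if $\mu,\nu\in\{1,2,3\}$ and $o=(\mu,\nu)$, or if $\mu=\nu\in\{1,2\}^2$ and $o=*$.
Otherwise $\tau_{o\mu\nu}=0$.

\subsubsection*{Its power}
Let $M=10s$, and from now on let $\mathbf x,\mathbf z$ be indexed by $I^M$.
Consider the vector
\begin{equation}
\label{eq: power}
	C^{\otimes M}\bigl(A^{\otimes M}\mathbf x\circ B^{\otimes M}\mathbf z\bigr),
\end{equation}
where the exponents denote Kronecker powers.
Multiplying $M$ copies of~\eqref{eq: tensor}, we see that the coefficient of $\lambda^{2M}$ in its entry $o\in O^M$ is
\begin{equation}
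\label{eq: coefficient}
	\sum_{\mu,\nu\in I^M}\mathbf x_\mu\mathbf z_\nu\prod_{h=1}^M\tau_{o_h\mu_h\nu_h}.
\end{equation}
Identify the numbers $1,\ldots,T$ with the $s$-element sets $S\subseteq\{1,\ldots,M\}$, and write $\bar S$ for the complement of $S$.
Index the rows of $U_S$ and the columns of $Z_S$ by $\{1,2,3\}^{\bar S}$, which has $K$ elements.
Index the inner dimension by $(\{1,2\}^2)^S$, which has $R$ elements.
A row or column index together with an inner index $r$ is an element of $I^M$, and this element determines $S$.
So we may set $\mathbf x_{(i,r)}=(U_S)_{ir}$ and $\mathbf z_{(j,r)}=(Z_S)_{rj}$ for all $S$ at once; the remaining entries are $0$.
Let $o_h=*$ for $h\in S$ and $o_h=(i_h,j_h)$ for $h\in\bar S$.
For this $o$ the sum~\eqref{eq: coefficient} equals $\sum_r(U_S)_{ir}(Z_S)_{rj}=(U_SZ_S)_{ij}$.

\subsubsection*{The circuit}
It remains to evaluate~\eqref{eq: power} modulo $\lambda^{2M+1}$ for the fixed vector $\mathbf z$.
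We store a polynomial as its $2M+1$ coefficients, so that multiplication by $\lambda$ needs no gates.

We apply $A^{\otimes M}$ in $M$ rounds, each of which applies $A$ along one coordinate.
A round computes at most $10^M$ polynomials, each a signed sum of $\Ocomp(1)$ shifted polynomials from the previous round.
This takes $\Ocomp(M^210^M)$ gates and depth $\Ocomp(M)$ in total. The same holds for $C^{\otimes M}$.

Between these two stages, each of $10^M$ polynomials is multiplied by an entry of $B^{\otimes M}\mathbf z$.
This entry is a fixed polynomial whose coefficients are integers of absolute value at most $3^M$.
Multiplication by such an integer takes $\Ocomp(M)$ gates by doubling and adding.
One product of polynomials therefore takes $\Ocomp(M^3)$ gates and depth $\Ocomp(M)$.
The whole circuit has depth $\Ocomp(M)$ and $\Ocomp(M^310^M)$ gates, which is $\Ocomp(ks^4)$ by~\eqref{eq: k}.
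\end{proof}

We now turn this circuit into a grammar, and check that random matrices do not have small grammars.

\begin{lemma}
\label{lem: word}
Let $s$ be large enough and $s^2\le L\le2^s$.
The word $w$ built by \wordtest{} satisfies $4^L\le|w|\le8^L$. Moreover:
\begin{enumerate}[(a)]
	\item if $Y_1,\ldots,Y_T$ are $R$-simple, then the numbers $4^L+y_1,\ldots,4^L+y_k$ lie on one addition chain of length $\Ocomp(ks^4)$,
	and $g(w)=\Ocomp(ks^4)$;
	\item if $Y_1,\ldots,Y_T$ are independent and uniform, then $g(w)>kL/(140s)$ with probability at least $1-2^{-kL/2}$.
\end{enumerate}
\end{lemma}

\begin{proof}
We have $4^L\le|w|\le2k\cdot4^L$, and $2k\le2^L$ by~\eqref{eq: k}.

(a) Write each $Y_S$ as in~\eqref{eq: simple} and take the circuit from Lemma~\ref{lem: circuit}.
Let $D=\Ocomp(s)$ be its depth.
As $L\ge s^2$, we have $L\ge D+2$ and $2^L\ge2R$.
The chain begins with all powers of two up to $4^L$ and with the positive number
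\[
	\beta=4^L-2^{L+D+1}-2R .
\]
This takes $\Ocomp(L)$ steps.

For every value $x$ in the circuit we add to the chain two positive numbers $x^+$ and $x^-$,
congruent modulo $2^L$ to $x$ and to $-x$.
For an input, including the constant $0$, we take the representatives from $[1,2^L]$ and use the binary method.
All inputs together cost $\Ocomp(L\cdot TKR)=\Ocomp(k\cdot LR/K)=\Ocomp(k)$ steps, because $LR\le8^s\le K$.
A gate costs two steps: for instance, we put $(x-y)^+=x^++y^-$ and $(x-y)^-=x^-+y^+$.
By induction on the depth, all these numbers are at most $2^{L+D}$.

Consider an entry $y$ of some $Y_S$.
Let $x$ be the corresponding entry of $U_SZ_S$, and let $e\in[-2R,2R]$ be the corresponding error.
Then $y\equiv x^++e\pmod{2^L}$, so there is an integer $h$ with
\[
	h\cdot2^L=2^{L+D+1}+y-x^+-e .
\]
The bounds on $y$, $x^+$ and $e$ give $0\le h<2^{D+2}$. By the choice of $\beta$,
\[
	4^L+y=x^++\beta+h\cdot2^L+(e+2R).
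\]
Both $h$ and $e+2R$ are nonnegative and have $\Ocomp(s)$ bits.
So $4^L+y$ is obtained from $x^+$ by adding $\beta$ and $\Ocomp(s)$ powers of two, all of which are already in the chain.
The total length is $\Ocomp(L+k+ks^4+ks)=\Ocomp(ks^4)$.

For the grammar, use one nonterminal generating $a^x$ for each element $x$ of the chain and one generating $b$.
Another $2k-1$ nonterminals concatenate the pieces of $w$.

(b) Let $G=\lfloor kL/(140s)\rfloor$.
An SLP of size at most $G$ can be padded to size exactly $G$, and each rule can be chosen in at most $G^2+2\le(kL)^2$ ways.
By~\eqref{eq: k} we have $\log(kL)\le35s$.
Hence at most $2^{70sG}\le2^{kL/2}$ words over $\{a,b\}$ have an SLP of size at most $G$.
The word $w$ determines $y_1,\ldots,y_k$, so it is uniform on a set of $2^{kL}$ words.
\end{proof}

The last lemma is the counterpart of Lemma~\ref{lem: word}(a) for one number. In it $R\ge2$ and $K\ge1$ are arbitrary.

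\begin{lemma}
\label{lem: number}
Let $Y$ be an $R$-simple $L$-bit $K\times K$ matrix, where $2^L\ge8R$.
For every choice of $t$, the number $n$ built by \numbertest{} satisfies
\[
	\ell(n)\le LK^2+K^2+\Ocomp(RKL).
\]
\end{lemma}

\begin{proof}
Take $U,Z,E$ from~\eqref{eq: simple}. Put $P=K^2$ and identify the position $p=jK+i$ with the pair $(i,j)$.
We pack the columns of $U$, and one constant column, into numbers smaller than $2^{LK}$:
\[
	D_r=\sum_{i<K}U_{ir}2^{Li}\quad(1\le r\le R),\qquad D_0=\sum_{i<K}(2^L-4R)\,2^{Li}.
\]
Let $F_j=D_0+\sum_rZ_{rj}D_r$ and $\sigma_p=(UZ)_{ij}+2^L-4R$. Then
\begin{equation}
\label{eq: blocks}
	\sum_{j<K}F_j2^{LKj}=\sum_{p<P}\sigma_p2^{Lp}.
\end{equation}

Define the carries by $h_0=0$ and
\[
	(UZ)_{ij}+2^L+E_{ij}=Y_{ij}+2^Lh_{p+1}.
\]
By~\eqref{eq: simple} they are integers.
The left-hand side is positive and smaller than $(R+2)2^L$, so $0\le h_{p+1}\le R+1$.
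Hence the correction $c_p=4R+E_{ij}-h_p$ lies in $[1,6R]$. It satisfies
\[
	\sigma_p+c_p=Y_{ij}+2^Lh_{p+1}-h_p .
\]
Multiply this by $2^{Lp}$ and sum over $p$. The carries telescope, and with~\eqref{eq: blocks} we obtain
\begin{equation}
\label{eq: horner}
	n=(t-h_P)\,2^{LP}+\sum_{p<P}c_p2^{Lp}+\sum_{j<K}F_j2^{LKj},
\end{equation}
where $t-h_P\ge2^L-R-1>0$.

The chain first builds $1,2,\ldots,6R$, the number $t-h_P$, and the nonzero numbers among $D_0,\ldots,D_R$.
With the binary method this takes $\Ocomp(RKL)$ steps.
Then it evaluates~\eqref{eq: horner} by Horner's rule, starting from $t-h_P$.
For $p=P-1,\ldots,0$ it doubles the current value $L$ times and adds $c_p$.
If $p=jK$, it also adds the at most $R+1$ nonzero summands of $F_j$.
This part takes at most $LP+P+(R+1)K$ steps.
\end{proof}

Both theorems now follow by choosing $L$.

\begin{theorem}
\label{thm: number}
Let $\varepsilon\in(0,1)$.
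Suppose that an algorithm running in time polynomial in $\log n$ approximates $\ell(n)$, for all large $n$, with additive error
\[
	(1-\varepsilon)\frac{\log n}{\log\log n}.
\]
Then $\SVP_\gamma$ with $\gamma=d^{\Ocomp(1/\varepsilon)}$ can be solved in randomised polynomial time.
\end{theorem}

\begin{proof}
Run \numbertest{} with $K=d^3$ and $L=\lceil(56/\varepsilon)\log d\rceil$. This takes time polynomial in $d$.
For large $d$ we have $\log m\le7\log d$, and so
\[
	\frac m{\log m}\ge\frac{LK^2}{7\log d}\ge\frac{8K^2}{\varepsilon}.
\]

Let $Y$ be $d^2$-simple and apply Lemma~\ref{lem: number} with $R=d^2$.
As $RKL=o(K^2)$, we get
\[
	\ell(n)\le m+2K^2\le m+\frac\varepsilon4\cdot\frac m{\log m}.
\]
With probability at least $2/3$ the estimate is thus at most $m+(1-3\varepsilon/4+o(1))\,m/\log m$, and then the test accepts.

If $Y$ is uniform, then $n$ is uniform in $[2^m,2^{m+1})$.
By Fact~\ref{fact: erdos}, $\ell(n)$ exceeds the threshold of the test with probability $1-o(1)$.
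Hence the test accepts with probability at most $1/3+o(1)$.
Lemma~\ref{lem: test} with $T=1$ gives the claim, as $d^22^L\le2d^{2+56/\varepsilon}$.
\end{proof}

\begin{theorem}
\label{thm: word}
Suppose that an algorithm running in quasi-polynomial time approximates $g(w)$ with ratio $\rho(N)$ on binary words of length $N$.
\begin{enumerate}[(a)]
	\item If $\rho(N)=\Ocomp((\log N)^{1-\varepsilon})$ for some $\varepsilon\in(0,1]$,
	then \SVP{} with a quasi-polynomial factor can be solved in randomised quasi-polynomial time.
	\item If $\rho(N)=o(\log N/(\log\log N)^5)$,
	then for every $\delta>0$ the problem \SVP{} with factor $2^{d^\delta}$ can be solved in randomised time $2^{d^\delta}$.
\end{enumerate}
\end{theorem}

\begin{proof}
Let the running time be at most $2^{(\log N)^c}$ for large $N$, where $c\ge1$.
For (a) take $L=\lceil s^{6/\varepsilon}\rceil$.
For (b) we may assume that $\delta<1$, and take $L=\lceil d^{\delta/(2c)}\rceil$.
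In both cases $s^2\le L\le d/2$ for large $d$, so Lemma~\ref{lem: word} applies
and the word built by \wordtest{} has $2L\le\log N\le3L$.

In both cases $\rho(N)=o(L/s^5)$.
Indeed, in (a) we have $\rho(N)=\Ocomp(L^{1-\varepsilon})=\Ocomp(L/s^6)$, and in (b) we have $\log\log N=\Theta(s)$.
Suppose that all matrices are $d^2$-simple, and hence $R$-simple.
By Lemma~\ref{lem: word}(a), with probability at least $2/3$ the estimate is at most $\rho(N)\cdot\Ocomp(ks^4)=o(kL/s)$, and the test accepts.
By Lemma~\ref{lem: word}(b), uniform matrices are accepted with probability at most $1/3+o(1)$.

Lemma~\ref{lem: test} now solves $\SVP_{d^22^L}$ in time $2^{\Ocomp(L^c)}$.
In (a) both the factor and the time are quasi-polynomial in $d$.
In (b) both are $2^{\Ocomp(d^{\delta/2})}$.
\end{proof}

The words used above are highly compressible.
Since the known ratio is $\Ocomp(\log(N/g))$, one may ask whether this is essential. It is not.
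The same lower bounds also apply to the problem solved by Yao's method.

\begin{corollary}
Theorem~\ref{thm: word} remains true if the algorithm approximates, instead of $g(w)$ for binary words,
\begin{enumerate}[(a)]
	\item $g(w)$ for words over an unbounded alphabet that satisfy $g(w)\ge N^\kappa$, for any fixed $\kappa<1$; or
	\item the least length of an addition chain containing a given set of numbers with sum $N$.
\end{enumerate}
\end{corollary}

\begin{proof}
(a) Choose an integer $c\ge1$ with $c/(c+1)\ge\kappa$.
Given a binary word $w$, let $W$ be the concatenation of $Q=|w|^c$ copies of $w$ over pairwise disjoint alphabets.
We claim that
\[
	g(W)+1=Q\,(g(w)+1).
\]
Joining $Q$ copies of a smallest SLP for $w$ gives the inequality $\le$.
For the converse take a smallest SLP for $W$, and call a nonterminal \emph{mixed} if its word uses more than one of the alphabets.
Such a word crosses a border between copies, so it occurs in $W$ only once.
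Thus each mixed nonterminal labels exactly one node of the derivation tree.
The maximal non-mixed nodes cut the $i$-th copy into $f_i$ pieces, and so there are $\sum_if_i-1$ mixed nonterminals.
If $g_i$ nonterminals use only the $i$-th alphabet, then $g_i+f_i-1\ge g(w)$.
Summing over $i$ proves the claim.

Now $g(W)\ge Q\ge|W|^\kappa$ and $\log|W|=(c+1)\log|w|$.
An estimate $v$ of $g(W)$ with ratio $\rho$ gives the estimate $(v+1)/Q$ of $g(w)$ with ratio $2\rho$, so Theorem~\ref{thm: word} applies.

(b) In \wordtest{} estimate the length of a shortest chain containing the numbers $4^L+y_i$, and let $v$ be this estimate plus $2k+1$.
The sum of these numbers lies in $[4^L,8^L]$.
A chain of length $r$ gives an SLP for $w$ of size $r+2k+1$, so $v\ge g(w)$ whenever the algorithm succeeds.
For simple matrices $v=\Ocomp(\rho\,ks^4)$ by Lemma~\ref{lem: word}(a).
The proof of Theorem~\ref{thm: word} uses nothing else about $v$.
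\end{proof}

Two questions remain open.
One is whether the factor $(\log\log N)^5$ in Theorem~\ref{thm: word} can be reduced to $\log\log N$ under a worst-case assumption.
The other is whether any bound of the form $(\log N)^{\Omega(1)}$ follows from the hardness of an \NPclass-complete problem.

\end{document}
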